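# Borsuk numbers grow at least like $\exp(n^{4/7-o(1)})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $b(n)$ be the least number such that every bounded subset of $\mathbb R^n$ of positive diameter can be partitioned into $b(n)$ sets of smaller diameter. Since the work of Kahn and Kalai in 1993, the best lower bounds have had the form $c^{\sqrt n}$. We prove that $b(n)\ge \exp(n^{4/7-o(1)})$.

## 1. Introduction

Borsuk [Bo] asked whether $b(n)=n+1$. Every bounded set lies in a body of constant width with the same diameter, so this is a question about diametrically maximal sets. It is a main motivation for the study of intersections of congruent balls and their coverings; see Lángi, Naszódi and Talata [LNT, §7].

The successive asymptotic lower bounds are the following.

| Source | Lower bound for large $n$ |
|---|---|
| Kahn and Kalai [KK], 1993 | $1.2^{\sqrt n}$ |
| Raigorodskii [Ra], 1999 | $(1.2255\ldots+o(1))^{\sqrt n}$ |
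| Akhiiarov, Koshelev, Kupavskii and Raigorodskii [AKKR], 2026 | $(1.37+o(1))^{\sqrt n}$, with base $1.3839$ along a subsequence |

Schramm [Sc] and Bourgain and Lindenstrauss [BL] proved $b(n)\le(\sqrt{3/2}+o(1))^n$. Two unpublished notes cited in [ABPR], which I have not seen, appear to improve this upper bound. See [Ka] for a survey.

We show that $\sqrt n$ is not the order of growth of $\log b(n)$.

**Theorem 1.** *For every $\varepsilon>0$ and all sufficiently large $n$,*
$$b(n)\ge \exp\big(n^{4/7-\varepsilon}\big).$$
*In particular, some body of constant width in $\mathbb R^n$ cannot be covered by fewer than $\exp(n^{4/7-\varepsilon})$ sets of smaller diameter.*

Our examples are infinite compact subsets of a sphere. We make no claim for the version of the problem restricted to finite sets, and we do not decide whether $b(n)$ grows exponentially.

### The idea

If a set of unit vectors has nonnegative inner products, then its orthogonal pairs are diametral. Kahn and Kalai obtain nonnegativity from a square, $\langle x\otimes x,y\otimes y\rangle=\langle x,y\rangle^2$. This squares the dimension, which is the source of $\sqrt n$.

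We obtain nonnegativity from a positive semidefinite matrix polynomial $M$ of degree $\delta$. If $M$ were a sum of squares, its range would contain polynomial vectors of degree $\delta/2$. We choose $M$ so that its range contains none of degree below $\delta$ (§3).

We then substitute two commuting random operators on matrices for the variables (§4). In a suitable limit, degree corresponds to the logarithm of rank. So the range of the resulting operator stays far from matrices of low rank (§5). A forbidden intersection theorem (§2) turns this into a lower bound on the number of parts (§6).

### Notation and standard facts

$\mathrm{Mat}_d$ is the space of real $d\times d$ matrices. We write $\langle\cdot,\cdot\rangle$ and $|\cdot|$ for the Euclidean (Frobenius) inner product and norm, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_1$ for the trace norm. A tuple $\theta\in\mathrm{Mat}_d^r$ is regarded as a block diagonal matrix, with singular values $\sigma_1\ge\sigma_2\ge\cdots$.

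An *isometry* is a matrix with orthonormal columns. Let $W$ be a $p\times q$ matrix with $p\ge q$. Its Euclidean distance from the set of isometries is
$$\rho(W)=\Big(\sum_{j\le q}(\sigma_j(W)-1)^2\Big)^{1/2}\le|W^TW-I|.$$

We use the following standard facts; see [Ve].

* An $L$-Lipschitz function of a standard Gaussian vector exceeds its mean by $s$ with probability at most $e^{-s^2/2L^2}$.
* A $p\times q$ standard Gaussian matrix has expected operator norm at most $\sqrt p+\sqrt q$.
* For $\eta\le1$, any subset of the unit ball of a $k$-dimensional normed space contains an $\eta$-net of size at most $(3/\eta)^k$.

## 2. A forbidden intersection theorem

Let $t\ge1$ be an integer and let $0<c\le1$. A linear subspace $R\subset\mathrm{Mat}_d^r$ is **$(t,c)$-spread** if
$$\sum_{j>t}\sigma_j(\theta)^2\ge c^2|\theta|^2\qquad\text{for all }\theta\in R.$$
Equivalently, every $\theta\in R$ is at distance at least $c|\theta|$ from all tuples of rank at most $t$.

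For $X,Y\in(\mathbb R^{K\times d})^r$ put
$$T(X,Y)=(X_1^TY_1,\dots,X_r^TY_r)\in\mathrm{Mat}_d^r .$$
Let $\gamma$ be the standard Gaussian measure on $(\mathbb R^{K\times d})^r$, and let
$$\Omega=\{X:\ 1\le\|X_a\|\le3\sqrt K\ \text{ for } a=1,\dots,r\}.$$
This set is compact. For fixed $r$, we have $\gamma(\Omega)\ge1/2$ when $K\ge d$ and $K$ is large.

The next result is in the spirit of the Frankl–Rödl theorem [FR] and its vector-valued version [KL], but the proof is Fourier-analytic.

**Proposition 2.** *For every $c\in(0,1]$ there is $\kappa\in(0,1)$ with the following property. Suppose that $R\subset\mathrm{Mat}_d^r$ is $(t,c)$-spread and that $rd^2\le\kappa tK$. Then every compact $A\subset\Omega$ with $\gamma(A)\ge e^{-\kappa tK}$ contains $X,Y$ such that $T(X,Y)\perp R$.*

**Proof.** Put $\eta=c^2/(8e^2)$. Choose $\kappa>0$ so small that
$$\kappa\le\eta^2/108\qquad\text{and}\qquad 3\kappa+\kappa\log(e/\kappa)\le c^2/8 .$$
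Put $H=tK$, $\nu=\dim R$ and $k=\lfloor c^2H/4\rfloor$. We may assume $\nu\ge1$. Then $1\le\nu\le\kappa H$ and $k\ge c^2H/8\ge2\nu$.

Let $X,Y$ be independent, each with law $\gamma$ conditioned on $A$. With $\pi_R$ the orthogonal projection onto $R$, set
$$\zeta=\frac{\pi_RT(X,Y)}{K\sqrt t}.$$

*Step 1: $\zeta$ is usually small.* Fix $X\in A$, and for the moment let $Y$ have law $\gamma$. Then $\langle\theta,T(X,Y)\rangle=\sum_a\langle X_a\theta_a,Y_a\rangle$ has variance at most $9K|\theta|^2$. So $\zeta$ is a centred Gaussian vector in $R$ with covariance at most $(9/H)I$.

Since $\mathbb E e^{\chi^2_\nu/4}=2^{\nu/2}$, the probability that $|\zeta|>\eta$ is at most $2^{\nu/2}e^{-\eta^2H/36}$. Conditioning on $Y\in A$ costs a factor of at most $e^{\kappa H}$. Hence
$$\mathbb P(|\zeta|>\eta)\le e^{2\kappa H-\eta^2H/36}\le e^{-1}.\tag{1}$$

*Step 2: $\zeta$ has a smooth density.* Let $U_\lambda$ be the integral operator with kernel $e^{i\lambda xy}$ on $L^2$ of the one-dimensional standard Gaussian measure. The kernel of $U_\lambda U_\lambda^*$ is $e^{-\lambda^2(x-x')^2/2}$. Its Gaussian integral in either variable is at most $(1+\lambda^2)^{-1/2}$. By Schur's test, $\|U_\lambda\|\le(1+\lambda^2)^{-1/4}$.

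For $0\ne\theta\in R$ let $\varphi(\theta)=\mathbb Ee^{i\langle\theta,\zeta\rangle}$. Consider the operator on $L^2(\gamma)$ with kernel $e^{i\langle\theta,T(X,Y)\rangle/(K\sqrt t)}$. The singular value decompositions of the $\theta_a$ give orthogonal changes of variables in $X$ and in $Y$. They turn this operator into a tensor product with $K$ factors $U_{\sigma_j/(K\sqrt t)}$ for each singular value $\sigma_j$ of $\theta$. Testing it on the indicator of $A$ gives
$$|\varphi(\theta)|\le\gamma(A)^{-1}\prod_j\Big(1+\frac{\sigma_j^2}{K^2t}\Big)^{-K/4}.$$

For $j>t$ the numbers $w_j=t\sigma_j^2/|\theta|^2$ lie in $[0,1]$, and their sum is at least $c^2t$. Apply the inequality $1+w_ju\ge(1+u)^{w_j}$ with $u=|\theta|^2/H^2$. We obtain
$$|\varphi(\theta)|\le e^{\kappa H}\big(1+|\theta|^2/H^2\big)^{-k}.$$

Let $v_\nu\le(2\pi e/\nu)^{\nu/2}$ be the volume of the unit ball of $R$. Since $k\ge2\nu$,
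$$\int_R|\theta|^k|\varphi(\theta)|\,d\theta\le e^{\kappa H}H^{k+\nu}\int_R\min(1,|\theta|^{-2\nu})\,d\theta=2v_\nu e^{\kappa H}H^{k+\nu}.\tag{2}$$
By Fourier inversion, $\zeta$ has a density $p$ of class $C^k$. Its $k$-th derivative in any unit direction is bounded by $(2\pi)^{-\nu}$ times the right side of (2).

*Step 3: the density cannot vanish near zero.* Suppose that the conclusion fails. By compactness of $A$, $p$ vanishes in a neighbourhood of $0$. Taylor's theorem then gives
$$p(q)\le\frac{|q|^k}{k!}\,(2\pi)^{-\nu}\,2v_\nu e^{\kappa H}H^{k+\nu}.$$
Integrating over $|q|\le\eta$ and using $k!\ge(k/e)^k$, we get
$$\mathbb P(|\zeta|\le\eta)\le2e^{\kappa H}\Big(\frac{e\eta H}{k}\Big)^k\Big(\frac{eH}{\nu}\Big)^\nu\le2\exp\Big(\kappa H-\frac{c^2H}8+\kappa H\log\frac e\kappa\Big)\le2e^{-2}.$$
Since $e^{-1}+2e^{-2}<1$, this contradicts (1). ∎

## 3. A positive matrix polynomial

The construction below uses a quaternionic structure on a Steiner bundle [DK]. Quaternionic determinants are a known source of nonnegative forms that are not sums of squares; see, for example, [NS].

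**Proposition 3.** *Let $\delta\ge2$ be even and let $r=2\delta+4$. There are a $2\delta\times r$ matrix $B(x)$ of real linear forms and a symmetric $r\times r$ matrix $M(x)$ of real forms of degree $\delta$, in the variables $x=(x_0,x_1,x_2)$, with these properties.*

* (a) *For all $x\in\mathbb R^3$, $M(x)$ is positive semidefinite and $M(x)B(x)^T=0$.*
* (b) *If $g$ is a vector of polynomials of degree less than $\delta$ and $B(x)g(x)\equiv0$, then $g=0$.*
* (c) *Every monomial of degree $\delta$ has a positive coefficient in every entry of $M$.*

**Proof.** We first work with complex matrices of half the size.

*The pencil.* In any even dimension, let $J$ be the block diagonal matrix with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Consider pencils $B(x)=x_0B_0+x_1B_1+x_2B_2$ of complex $\delta\times(\delta+2)$ matrices.

The matrices of rank less than $\delta$ form a variety of codimension $3$, while $\mathbb{CP}^2$ has dimension $2$. So the pencils that drop rank at some point of $\mathbb{CP}^2$ form a proper algebraic subset of the space of pencils.

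The pencils with $J\overline{B_i}=B_iJ$ for all $i$ are the fixed points of an antilinear involution of this space, so they are Zariski dense. We may therefore fix such a pencil with $\operatorname{rank}B(x)=\delta$ for all $x\in\mathbb C^3\setminus\{0\}$.

Define an antisymmetric matrix $P(x)$ of forms of degree $\delta$ by
$$y^TP(x)z=\det\begin{pmatrix}B(x)\\y^T\\z^T\end{pmatrix}.$$
For $x\ne0$ we have $\ker P(x)=\operatorname{ran}B(x)^T$. Thus $P(x)$ has rank $2$, and antisymmetry gives $\operatorname{ran}P(x)=\ker B(x)$.

*Property (b).* Let $\mathcal K$ be the kernel of the surjection $B:\mathcal O^{\delta+2}\to\mathcal O(1)^\delta$ of vector bundles on $\mathbb{CP}^2$. We have just seen that
$$0\to\mathcal O(-1)^\delta\xrightarrow{\,B^T\,}\mathcal O^{\delta+2}\xrightarrow{\,P\,}\mathcal K(\delta)\to0$$
is exact on every fibre.

On $\mathbb{CP}^2$ one has $H^0(\mathcal O(l))=0$ for $l<0$, and $H^1(\mathcal O(l))=0$ for all $l$ [Ha, Theorem III.5.1]. Twisting the sequence by $\mathcal O(e-\delta)$ gives $H^0(\mathcal K(e))=0$ for every integer $e<\delta$. This space consists of the homogeneous solutions of $Bg=0$ of degree $e$, so (b) holds.

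*Property (a).* Let $x\ne0$ be real, and let $u\in\ker B(x)$ be a unit vector. Then $v=J\bar u$ is a unit vector in $\ker B(x)$ orthogonal to $u$. Hence $P(x)=\lambda(x)(uv^T-vu^T)$ with $\lambda(x)\ne0$. Since $v^TJ=u^*$ and $u^TJ=-v^*$,
$$P(x)J=\lambda(x)(uu^*+vv^*),\qquad\lambda(x)=\tfrac12\operatorname{tr}(P(x)J).$$

From $\overline{B(x)}=J^{-1}B(x)J$ and $\det J=1$ we get $\overline{P(x)}=J^TP(x)J$. It follows that $\lambda(x)$ is real. It is continuous and nonzero on the connected set $\mathbb R^3\setminus\{0\}$, so it has constant sign.

Thus, for a fixed choice of sign, $M(x)=\pm P(x)J$ is a positive multiple of the orthogonal projection onto $\ker B(x)$. In particular it is Hermitian and positive semidefinite, and $M(x)B(x)^*=0$. Identifying $\mathbb C$ with $\mathbb R^2$, we obtain real matrices of the stated sizes that satisfy (a) and (b), with $M\not\equiv0$.

*Property (c).* Write $y^TM(x)z=\Psi(x,\dots,x;y,z)$, where $\Psi$ is multilinear and symmetric in its first $\delta$ arguments. Choose $x_*,y_*$ with $y_*^TM(x_*)y_*>0$.

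Take a basis $\xi_0,\xi_1,\xi_2$ of $\mathbb R^3$ consisting of vectors very close to $x_*$, and a basis $y_1,\dots,y_r$ of $\mathbb R^r$ consisting of vectors very close to $y_*$. By continuity, all the numbers $\Psi(\xi_{i_1},\dots,\xi_{i_\delta};y_a,y_b)$ are positive.

Let $\Xi$ and $Y$ be the matrices with these bases as columns. Replace $M(x)$ by $Y^TM(\Xi x)Y$, and $B(x)$ by $B(\Xi x)(Y^T)^{-1}$. This preserves (a) and (b), and it gives (c). ∎

## 4. Random matrices

Part (a) below is a quantum expander estimate, and its proof adapts a moment argument of Pisier [Pi]. Part (b) says that the images of any small subspace are almost orthogonal, even after tensoring with an identity matrix. In this section $C$ denotes absolute constants.

**Proposition 4.** *Let $m\ge2$ and $D\ge m^2$. There are symmetric $G_1,\dots,G_m\in\mathrm{Mat}_D$ such that the following holds for every $\ell\ge1$, with $\hat G_i=G_i\otimes I_\ell$.*

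* (a) *Let $F\theta=m^{-1/2}\sum_i\hat G_i\theta\hat G_i$, and let $\Pi$ be the orthogonal projection of $\mathrm{Mat}_{D\ell}$ onto $I_D\otimes\mathrm{Mat}_\ell$. Then $|(F-\sqrt m\,\Pi)\theta|\le C|\theta|$ for all $\theta$.*
* (b) *For every $D\ell\times z$ isometry $Z$ with $z\le D/m^2$, the matrix $W_Z=[\hat G_1Z,\dots,\hat G_mZ]$ satisfies $\rho(W_Z)\le C\sqrt{z\log m}$.*

**Proof.** Take $G_i=(\Gamma_i+\Gamma_i^T)/\sqrt{2D}$, with independent standard Gaussian matrices $\Gamma_i$. We show that each part holds with probability at least $2/3$.

**(a)** It suffices to treat $\ell=1$. We have $\mathbb E\,G_i\theta G_i=\Pi\theta+\theta^T/D$. By Markov's inequality, it is therefore enough to show that
$$\mathbb E\Big\|\sum_i(G_i\otimes G_i-\mathbb E\,G_i\otimes G_i)\Big\|\le C\sqrt m.$$

Let $G_i'$ be independent copies. The matrices $U_i=(G_i+G_i')/\sqrt2$ and $V_i=(G_i-G_i')/\sqrt2$ are again independent copies of $G_1$, and
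$$G_i\otimes G_i-G_i'\otimes G_i'=U_i\otimes V_i+V_i\otimes U_i.$$
By Jensen's inequality, it suffices to bound $\mathbb E\|\sum_iU_i\otimes V_i\|$.

Let $p=\lceil\log D\rceil$ and $\mu=\mathbb E\operatorname{tr}G_1^{2p}$. Then $\mu\le D\,\mathbb E\|G_1\|^{2p}\le C^{2p}$. For a word $w\in\{1,\dots,m\}^{2p}$, let $U_w$ be the corresponding product. All covariances of matrix entries are nonnegative, so Wick's formula gives $0\le\mathbb E\operatorname{tr}U_w\le\mu$. Therefore
$$\mathbb E\operatorname{tr}\Big(\sum_iU_i\otimes V_i\Big)^{2p}=\sum_w(\mathbb E\operatorname{tr}U_w)^2\le\mu\,\mathbb E\operatorname{tr}\Big(\sum_iU_i\Big)^{2p}=m^p\mu^2 .$$
Taking $2p$-th roots proves (a).

**(b)** *Step 1: the case $\ell=1$.* Fix $Z$. Each entry of $W_Z^TW_Z-I$ has second moment at most $C/D$. This is a direct computation when the columns of $Z$ are coordinate vectors, and the general case follows by orthogonal invariance. Hence
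$$\mathbb E\rho(W_Z)\le Cmz/\sqrt D\le C\sqrt z.$$

As a function of $(\Gamma_i)$, $\rho(W_Z)$ is $\sqrt{2/D}$-Lipschitz. So it exceeds its mean by $s$ with probability at most $e^{-Ds^2/4}$.

For each $z$, take an $m^{-1/2}$-net of the $D\times z$ isometries in operator norm, of size at most $(3\sqrt m)^{Dz}$. Apply the tail bound with $s=C\sqrt{z\log m}$, and sum over the nets and over $z$. With probability at least $2/3$, the required estimate holds on all the nets and $\max_i\|G_i\|\le C$.

Replacing $Z$ by a nearest net point changes $W_Z$ by at most $C\sqrt z$ in Euclidean norm. So on this event, with $\beta=C\sqrt{\log m}$,
$$\rho(W_Z)\le\beta\sqrt z\quad\text{for all } D\times z\text{ isometries }Z\text{ with }z\le D/m^2.\tag{3}$$
The rest of the proof is deterministic.

*Step 2: nested subspaces.* Let $e_1,\dots,e_z\in\mathbb R^D$ be orthonormal, with $z\le D/m^2$. We construct an orthonormal family $(q_{ia})_{i\le m,\,a\le z}$ such that the errors $\epsilon_a=\sum_i|G_ie_a-q_{ia}|^2$ satisfy
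$$\Big(\sum_{a\le\min(16^l,z)}\epsilon_a\Big)^{1/2}\le16\beta\,4^l\qquad(l=0,1,\dots).\tag{4}$$

For $l=0$, use (3). Now suppose that the vectors with $a\le16^{l-1}<z$ have been chosen, and let $Q_{\rm old}$ be the isometry they form.

By (3), the matrix with columns $G_ie_a$, $a\le\min(16^l,z)$, is within $\beta4^l$ of an isometry $[Q',Q'']$. Here $Q'$ corresponds to the old columns. By induction, $|Q_{\rm old}-Q'|\le h:=5\beta4^l$.

Put $Y=(I-Q_{\rm old}Q_{\rm old}^T)Q''$. Then
$$\rho(Y)\le|Y-Q''|=|(Q_{\rm old}-Q')^TQ''|\le h.$$
The columns of $Y$ lie in $(\operatorname{ran}Q_{\rm old})^\perp$. Since $mz\le D$, the dimension of this space is at least the number of columns of $Y$. So there is an isometry $Q_{\rm new}$ into this space with $|Q_{\rm new}-Y|\le h$.

The isometry $[Q_{\rm old},Q_{\rm new}]$ has total error at most $\beta4^l+3h=16\beta4^l$. This proves (4).

It follows from (4) that $\sum_{a\le p}\epsilon_a\le(64\beta)^2p$ for all $p\le z$. Summation by parts then gives
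$$\sum_a\sigma_a^2\epsilon_a\le(64\beta)^2\sum_a\sigma_a^2\qquad\text{whenever }\sigma_1\ge\dots\ge\sigma_z\ge0.$$

*Step 3: general $\ell$.* Let $\xi$ be any $D\times z$ matrix, with singular value decomposition $\xi=\sum_{a\le z}\sigma_ae_av_a^T$. Apply Step 2 to $(e_a)$, and let $Q_\xi$ be the matrix with blocks $\sum_a\sigma_aq_{ia}v_a^T$, $i=1,\dots,m$. Then
$$Q_\xi^TQ_\xi=I_m\otimes\xi^T\xi,\qquad\big|[G_1\xi,\dots,G_m\xi]-Q_\xi\big|\le64\beta|\xi|.$$

A $D\ell\times z$ isometry $Z$ is a vertical stack of $D\times z$ matrices $\xi_1,\dots,\xi_\ell$ with $\sum_k\xi_k^T\xi_k=I_z$. The matrix $\hat G_i$ acts on each of them by $G_i$. Let $Q$ be the vertical stack of the $Q_{\xi_k}$. Then $Q$ is an isometry, and
$$|W_Z-Q|^2\le(64\beta)^2\sum_k|\xi_k|^2=(64\beta)^2z.\qquad∎$$

## 5. A spread subspace

Fix an even $\delta\ge4$, and take $r,B,M$ from Proposition 3. From now on constants may depend on $\delta$. Put
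$$\alpha_1=\delta,\qquad\alpha_2=\delta+1,\qquad\tau=\delta^2-1,\qquad\tau'=\tau+\alpha_2,\qquad S=\tau+2\alpha_2 .$$
For an integer $N\ge2$ put
$$m_j=N^{\alpha_j},\qquad D=N^{S+1}m_2^2=N^{(\delta+2)^2},\qquad d=D^2,\qquad t=N^\tau .$$

Write $\mathbb R^d=\mathbb R^D\otimes\mathbb R^D$. For $j=1,2$, apply Proposition 4 with $m=m_j$ on the $j$-th tensor factor, and with $\ell=D$. This gives operators $F_j$ and $\Pi_j$ on $\mathrm{Mat}_d$. The operators $F_1,F_2$ are self-adjoint, and they commute because they act on different factors.

Writing $B(x)=\sum_ix_iB_i$, define
$$\mathbf B=B_0\otimes\mathrm{id}+B_1\otimes F_1+B_2\otimes F_2:\ \mathrm{Mat}_d^r\to\mathrm{Mat}_d^{2\delta},\qquad R=\ker\mathbf B .$$

**Proposition 5.** *There is $c>0$ such that $R$ is $(t,c)$-spread for all sufficiently large $N$.*

We prove this by passing to a limit. In the limit, $F_1$ and $F_2$ act on matrices of low rank as multiplication by two independent variables.

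### 5.1. The limit space

The operators $\tilde F_j=F_j-\sqrt{m_j}\,\Pi_j$ are self-adjoint, commute, and are bounded uniformly in $N$.

A matrix of Euclidean norm one in the range of $\Pi_j$ has operator norm at most $D^{-1/2}$. Hence $|\Pi_j\theta|\le D^{-1/2}\|\theta\|_1$, and so
$$|F_j\theta-\tilde F_j\theta|\le m_2^{-1/2}|\theta|\qquad\text{if }\operatorname{rank}\theta\le N^{S+1}.\tag{5}$$

Fix a free ultrafilter on the integers $N\ge2$. Limits and $o(\cdot)$ are taken along it. Let $\mathcal H$ be the Hilbert space ultraproduct of the spaces $\mathrm{Mat}_d$. Its elements are the sequences $(\theta_N)$ with $|\theta_N|$ bounded, modulo those with $\lim|\theta_N|=0$. Its inner product is $\lim\langle\theta_N,\theta_N'\rangle$. The $\tilde F_j$ induce commuting bounded self-adjoint operators on $\mathcal H$, denoted by the same symbols.

For an integer $s$, let $\mathcal H_s$ be the closure of the linear space of classes represented by sequences with $\operatorname{rank}\theta_N=O(N^s)$. Thus $\mathcal H_s=0$ for $s<0$. Put
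$$V_s=\mathcal H_s\cap\mathcal H_{s-1}^\perp .$$
The operator $F_j$ multiplies rank by at most $m_j$. So (5) gives
$$\tilde F_j\mathcal H_s\subset\mathcal H_{s+\alpha_j}\qquad(s\le S).\tag{6}$$

**Lemma 6.** *Let $\theta\in\mathcal H$ be represented by $(\theta_N)$.*

* (i) *If $\|\theta_N\|=o(N^{-s/2})$, then $\theta\perp\mathcal H_s$.*
* (ii) *If $\|\theta_N\|_1=O(N^{s/2})$, then $\theta\in\mathcal H_s$.*
* (iii) *If $\theta\in V_s$, then the representative can be chosen with $\operatorname{rank}\theta_N=O(N^{s+1/2})$ and $\|\theta_N\|=o(N^{-(s-1)/2})$.*

**Proof.** Part (i) follows from $|\langle\theta_N,\zeta\rangle|\le\|\theta_N\|\sqrt{\operatorname{rank}\zeta}\,|\zeta|$.

For (ii), fix $\eta>0$. Discard the terms of the singular value decomposition with singular values below $\eta N^{-s/2}$. What remains has rank $O(N^s/\eta)$, and the discarded part has squared norm $O(\eta)$. Now let $\eta\to0$.

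For (iii), note that if $\theta_N'$ is a sum of some terms of the singular value decomposition of $\theta_N$, then $|\theta'|^2=\langle\theta,\theta'\rangle$. So $\theta'=0$ in $\mathcal H$ as soon as $\theta'\perp\theta$.

By (i), this applies to the part with singular values below $N^{-s/2-1/4}$. For each fixed $\eta>0$ it also applies to the part with singular values above $\eta N^{-(s-1)/2}$, because that part lies in $\mathcal H_{s-1}$. The latter part is therefore still null when $\eta=\eta_N$ tends to zero slowly enough along the ultrafilter. Discarding both parts gives the required representative. ∎

### 5.2. The operators shift the grading

**Lemma 7.** *For $j=1,2$ and $s\le S$ there are linear isometries $L_j:V_s\to V_{s+\alpha_j}$ such that*
$$\tilde F_j\theta=L_j\theta+L_j^*\theta\qquad(\theta\in V_s,\ s\le S).$$
*Here $L_j^*:V_s\to V_{s-\alpha_j}$ is the adjoint of $L_j:V_{s-\alpha_j}\to V_s$.*

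**Proof.** We drop the index $j$. Represent $\theta\in V_s$ as in Lemma 6(iii). Write $\theta_N=Z\vartheta Z^T$, where $Z$ is an isometry onto the sum of the row and column spaces of $\theta_N$. It has $O(N^{s+1/2})$ columns, which is at most $D/m^2$ for large $N$.

By Proposition 4(b), $W_Z=Q+\Delta$, where $Q$ is an isometry and $|\Delta|^2=O(N^{s+1})$. Put $\Theta=m^{-1/2}I_m\otimes\vartheta$. Then
$$|\Theta|=|\theta_N|,\qquad\|\Theta\|=o(N^{-(s+\alpha-1)/2}),$$
and
$$F\theta_N=W_Z\Theta W_Z^T=Q\Theta Q^T+(Q\Theta\Delta^T+\Delta\Theta Q^T)+\Delta\Theta\Delta^T .$$
By (5), the left side is bounded and represents $\tilde F\theta$. We examine the three terms on the right.

* The middle term has norm at most $2\|\Theta\|\,|\Delta|=o(N^{1-\alpha/2})$, so it is null.
* The last term is bounded, because the other terms are. Its trace norm is at most $\|\Theta\|\,|\Delta|^2=O(N^{(s+3-\alpha)/2})$. Since $\alpha\ge4$, Lemma 6(ii) puts its class in $\mathcal H_{s-1}$.
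* The class of the first term has norm $|\theta|$, and it is orthogonal to $\mathcal H_{s+\alpha-1}$ by Lemma 6(i). By (6) and the two previous points, it lies in $\mathcal H_{s+\alpha}$. So it lies in $V_{s+\alpha}$.

Let $L\theta$ be the projection of $\tilde F\theta$ onto $V_{s+\alpha}$. We have shown that $L$ is an isometry and that $\tilde F\theta-L\theta\in\mathcal H_{s-1}$.

Finally, for $\zeta\in V_{s'}$ with $s'<s$, self-adjointness gives
$$\langle\tilde F\theta-L\theta,\zeta\rangle=\langle\theta,\tilde F\zeta\rangle=\langle\theta,L\zeta\rangle .$$
This vanishes unless $s'=s-\alpha$, and it identifies $\tilde F\theta-L\theta$ with $L^*\theta$. ∎

The next lemma is a graded form of the Wold decomposition for doubly commuting isometries [Sł]. This is where we use $\alpha_1\ne\alpha_2$.

**Lemma 8.** *There are a real vector space $E$ and an injective linear map $\Lambda:\mathcal H_{\tau'}\to\mathbb R[x_1,x_2]\otimes E$ such that, for all $\theta\in\mathcal H_\tau$,*
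$$\deg\Lambda\theta<\delta\qquad\text{and}\qquad\Lambda\tilde F_j\theta=x_j\Lambda\theta\quad(j=1,2).$$

**Proof.** Let $\theta\in V_s$ with $s\le\tau'=S-\alpha_2$. Expand $\tilde F_1\tilde F_2\theta=\tilde F_2\tilde F_1\theta$ by Lemma 7. The four numbers $s\pm\alpha_1\pm\alpha_2$ are distinct, so we may compare components. On $\mathcal H_{\tau'}$ this gives
$$L_1L_2=L_2L_1,\qquad L_1^*L_2=L_2L_1^*,\qquad L_1L_2^*=L_2^*L_1,\qquad L_1^*L_2^*=L_2^*L_1^* .\tag{7}$$
Also $L_j^*L_j=\mathrm{id}$ on this space.

For $0\le s\le\tau'$ put $E_s=V_s\cap\ker L_1^*\cap\ker L_2^*$, and let $E=\bigoplus_sE_s$. We claim that there is an orthogonal decomposition
$$V_s=\bigoplus_{\substack{a,b,s'\ge0\\ s'+a\alpha_1+b\alpha_2=s}}L_1^aL_2^bE_{s'}\qquad(s\le\tau').\tag{8}$$

For $\theta\in V_s$, the vector $(\mathrm{id}-L_2L_2^*)(\mathrm{id}-L_1L_1^*)\theta$ lies in $E_s$, by (7). It differs from $\theta$ by an element of $L_1V_{s-\alpha_1}+L_2V_{s-\alpha_2}$. By induction on $s$, the spaces in (8) span $V_s$.

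For orthogonality, take vectors from two summands with $a>a'$. Then
$$\langle L_1^aL_2^bw,\,L_1^{a'}L_2^{b'}w'\rangle=\langle L_1^{a-a'-1}L_2^bw,\,L_2^{b'}L_1^*w'\rangle=0 .$$
The case $b\ne b'$ is symmetric. This proves (8).

Define polynomials by $u_{-1}=0$, $u_0=1$ and $xu_a(x)=u_{a+1}(x)+u_{a-1}(x)$. Then $\deg u_a=a$ for $a\ge0$. Set
$$\Lambda(L_1^aL_2^bw)=u_a(x_1)u_b(x_2)\otimes w.$$
By (8), this defines an injective linear map on $\mathcal H_{\tau'}$.

For a summand of $\mathcal H_\tau$, Lemma 7 and (7) give
$$\tilde F_1L_1^aL_2^bw=L_1^{a+1}L_2^bw+L_1^{a-1}L_2^bw,$$
where the last term is absent if $a=0$. This is the recurrence for $u_a$, so $\Lambda\tilde F_1=x_1\Lambda$ on $\mathcal H_\tau$. The same argument applies to $\tilde F_2$.

Finally, such a summand has $(a+b)\delta\le a\alpha_1+b\alpha_2\le\delta^2-1$. Hence $a+b<\delta$. ∎

### 5.3. Proof of Proposition 5

Suppose that the proposition fails. Then, along an infinite set of integers $N$, there are unit vectors $\theta_N\in R$ whose distance from the tuples of rank at most $N^\tau$ tends to zero. Choose the ultrafilter to contain this set. The sequence defines a unit vector $\theta\in\mathcal H_\tau^r$.

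Let $\tilde{\mathbf B}$ be obtained from $\mathbf B$ by replacing each $F_j$ with $\tilde F_j$. Let $\zeta_N\in\mathrm{Mat}_d^{2\delta}$ be a bounded sequence of rank $O(N^{\tau'})$. By (5),
$$\langle\tilde{\mathbf B}\theta,\zeta\rangle=\lim\langle\theta_N,\tilde{\mathbf B}^T\zeta_N\rangle=\lim\langle\theta_N,\mathbf B^T\zeta_N\rangle=0 .$$
So $\tilde{\mathbf B}\theta$ is orthogonal to $\mathcal H_{\tau'}^{2\delta}$. By (6) it also belongs to that space. Hence $\tilde{\mathbf B}\theta=0$.

Applying $\Lambda$ in each coordinate, we get
$$B(1,x_1,x_2)\,\Lambda\theta=0,\qquad\deg\Lambda\theta<\delta,\qquad\Lambda\theta\ne0.$$
A suitable linear functional on $E$ turns $\Lambda\theta$ into a nonzero vector of real polynomials with the same properties. Its homogenization contradicts Proposition 3(b). ∎

## 6. Proof of Theorem 1

Keep the notation of §5, and let $N$ be large. Take $c$ from Proposition 5 and the corresponding $\kappa$ from Proposition 2. Neither depends on $N$. Put
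$$K=\Big\lceil\frac{rd^2}{\kappa t}\Big\rceil .$$
Then $K\ge d$, so $\gamma(\Omega)\ge1/2$.

**A positive operator.** Write $M(1,x_1,x_2)=\sum_{p+q\le\delta}M^{pq}x_1^px_2^q$, and define an operator on $\mathrm{Mat}_d^r$ by
$$\mathbf M=\sum_{p+q\le\delta}M^{pq}\otimes F_1^pF_2^q .$$
The commuting self-adjoint operators $F_1,F_2$ have a common orthonormal eigenbasis. In this basis, Proposition 3(a) shows that $\mathbf M$ is positive semidefinite and that $\mathbf M\mathbf B^T=0$. Since $R^\perp=\operatorname{ran}\mathbf B^T$,
$$\langle T,\mathbf MT\rangle\ge0\ \text{ for all }T\in\mathrm{Mat}_d^r,\quad\text{with equality if }T\perp R.\tag{9}$$

**The point set.** By the definition of $F_j$,
$$F_1^pF_2^q\theta=m_1^{-p/2}m_2^{-q/2}\sum_wG_w\theta G_w^T.$$
Here $w$ runs over $m_1^pm_2^q$ words, and $G_w\in\mathrm{Mat}_d$ is the corresponding product of matrices.

By Proposition 3(c), the numbers $\mu_{ab}^{pq}=M^{pq}_{ab}\,m_1^{-p/2}m_2^{-q/2}$ are positive. For $X\in\Omega$, define a list of $K\times K$ matrices by
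$$\Phi(X)=\Big(\sqrt{\mu_{ab}^{pq}}\;X_aG_wX_b^T\Big)_{a,b,p,q,w}.$$
We regard $\Phi(X)$ as a vector in a Euclidean space $\mathbb R^{n_N}$. It is nonzero, since one of its entries is a positive multiple of $X_1X_1^T$.

Write $T=T(X,Y)$. Cyclicity of the trace gives
$$\langle X_aG_wX_b^T,\;Y_aG_wY_b^T\rangle=\operatorname{tr}(G_w^TT_aG_wT_b^T)=\langle T_a,\;G_wT_bG_w^T\rangle .$$
Multiplying by $\mu_{ab}^{pq}$ and summing, we obtain
$$\langle\Phi(X),\Phi(Y)\rangle=\langle T,\mathbf MT\rangle .\tag{10}$$

Let $\psi(X)=\Phi(X)/|\Phi(X)|$ and $\mathcal S=\psi(\Omega)$. This is a compact subset of the unit sphere. By (9) and (10), all distances in $\mathcal S$ are at most $\sqrt2$, and
$$|\psi(X)-\psi(Y)|=\sqrt2\qquad\text{whenever }T(X,Y)\perp R.$$
Such pairs exist, by Proposition 2 with $A=\Omega$. Hence $\operatorname{diam}\mathcal S=\sqrt2$.

**The number of parts.** Cover $\mathcal S$ by sets of diameter less than $\sqrt2$. We may take these sets closed. Their preimages under $\psi$ are compact, cover $\Omega$, and contain no pair with $T(X,Y)\perp R$.

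By Propositions 2 and 5, each preimage has Gaussian measure less than $e^{-\kappa tK}$. So the number of sets is at least
$$\tfrac12e^{\kappa tK}\ge\tfrac12e^{rd^2}\ge\exp\big(N^{4(\delta+2)^2}\big).$$

**The dimension.** We have $K=O(N^{4(\delta+2)^2-(\delta^2-1)})$, and hence
$$n_N=r^2K^2\sum_{p+q\le\delta}m_1^pm_2^q=O\big(K^2N^{\delta(\delta+1)}\big).$$
Thus $n_N\le C_\delta N^{7\delta^2+33\delta+34}$ for a constant $C_\delta$.

Given a large $n$, choose the largest $N$ for which this bound is at most $n$. Then $\mathcal S$ embeds isometrically in $\mathbb R^n$. So for some $c_\delta>0$ and all large $n$,
$$b(n)\ge\exp\big(c_\delta\,n^{\omega(\delta)}\big),\qquad\omega(\delta)=\frac{4(\delta+2)^2}{7\delta^2+33\delta+34}.$$

Already $\omega(4)=72/139>1/2$, and $\omega(\delta)\to4/7$ as $\delta\to\infty$. Choosing an even $\delta\ge4$ with $\omega(\delta)>4/7-\varepsilon$ proves the bound on $b(n)$. Any body of constant width $\sqrt2$ containing $\mathcal S$ gives the second assertion. ∎
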